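\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Av}{Av}
\numberwithin{equation}{section}

\begin{document}

\title[Continuity of the IDS for Isotropic Media]{Continuity of the Integrated Density of States for H\"older Continuous Isotropic Media and for Schr\"odinger Operators in Five Dimensions}
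\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Acoustic and Maxwell operators with stationary coefficients describe waves in crystals, quasicrystals, and random media. We show that in three dimensions their integrated density of states is log-H\"older continuous whenever the medium is isotropic and H\"older continuous with exponent above $3/4$. In particular, periodic media of this kind have no flat bands, although anisotropic media of the same regularity can have them. The same argument gives log-H\"older continuity for bounded stationary Schr\"odinger potentials in five dimensions whose correlations are $O(|x|^{-\kappa})$ for some $\kappa>1$. Unique continuation is not used. We close with some questions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Prologue}
The integrated density of states (IDS) counts the modes of an infinite medium per unit volume. It jumps when a positive density of modes share one energy. For discrete models this phenomenon is well understood. On Delone graphs, jumps correspond to locally supported eigenfunctions \cite{KLS}. For Schr\"odinger operators on $\Z^d$ there are no jumps, and the IDS is log-H\"older continuous \cite{CS,DS}.

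The discrete arguments use the fact that the boundary of a box carries few degrees of freedom. This fails in the continuum, and continuity of the IDS of ergodic Schr\"odinger operators on $\R^d$ is one of the problems on Simon's list \cite{Simon}. Bourgain and Klein \cite{BK} solved it for bounded potentials in dimensions $d\le3$. Their proof uses quantitative unique continuation, which is the source of the restriction on $d$. Wegner estimates give continuity for particular models with regularly distributed coupling constants; see \cite{CHK} for Schr\"odinger operators and \cite{FK} for classical waves.

For classical waves the question is delicate even in a three-dimensional periodic medium, where a jump is the same thing as a flat band. The method of Thomas \cite{Thomas} excludes flat bands in sufficiently smooth isotropic media; see \cite{Shen} for scalar operators, \cite{Morame} for the Maxwell operator, and the surveys \cite{KuchPhot,KuchOver}. Generic periodic tensors are studied in \cite{Generic}. In the opposite direction, Filonov \cite{Filonov} found an anisotropic medium, H\"older continuous with every exponent below one, that has a compactly supported eigenfunction and hence a flat band. Demchenko \cite{Demchenko} gave a counterpart for the Maxwell system. This leaves the question of whether \emph{isotropic} media with less than one derivative can behave in the same way.

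We show that they cannot when the H\"older exponent exceeds $3/4$, whether or not the medium is periodic. The proof also answers Simon's question in dimension five for potentials with mildly decaying correlations.

\subsection{Setting and Results}
Let $(T_x)_{x\in\R^d}$ be a jointly measurable, measure-preserving action on a standard probability space $\Omega$. A field is \emph{stationary} if it has the form $g_\omega(x)=\tilde g(T_x\omega)$; we suppress $\omega$ from now on. Periodic and $\Z^d$-stationary fields become stationary after a uniformly random shift. All bounds on coefficients are assumed to be uniform in $\omega$.

For a self-adjoint operator $H$ with stationary coefficients, the \emph{density of states measure} is
\[
\nu_H(B)=\Ex\,\Tr\big(1_Q\,1_B(H)\,1_Q\big),\qquad Q=[0,1]^d .
\]
The IDS is its distribution function. We call the IDS \emph{log-H\"older continuous} on an open set $U\subseteq\R$ if there is $\vartheta>0$ such that
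\[
\nu_H\big([E-\eta,E+\eta]\big)\le C\,(\log(1/\eta))^{-\vartheta}
\]
for small $\eta>0$, uniformly for $E$ in compact subsets of $U$. In particular, $\nu_H$ then has no atoms in $U$.

\begin{notation}
An \emph{$s$-medium} is a real scalar stationary field $\gamma$ with $C^{-1}\le\gamma\le C$ and $|\gamma(x)-\gamma(y)|\le C|x-y|^s$. The letter $V$ denotes a real bounded stationary field, with no regularity assumed.
\end{notation}

\begin{theorem}\label{t:sound}
If $\gamma$ is an $s$-medium on $\R^3$ with $s>3/4$, then the IDS of $H=-\dv\gamma\nabla+V$ is log-H\"older continuous on $\R$.
\end{theorem}

The Maxwell operator with permittivity $\gamma_1$ and permeability $\gamma_2$ is the self-adjoint operator
\[
\calM=\begin{bmatrix}0& i\gamma_1^{-1/2}\curl\gamma_2^{-1/2}\\ -i\gamma_2^{-1/2}\curl\gamma_1^{-1/2}&0\end{bmatrix}
\]
on $L^2(\R^3;\C^6)$. Static fields always make $0$ an eigenvalue.

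\begin{theorem}\label{t:light}
If $\gamma_1,\gamma_2$ are $s$-media on $\R^3$ with $s>3/4$, then the IDS of $\calM$ is log-H\"older continuous on $\R\setminus\{0\}$.
\end{theorem}

\begin{theorem}\label{t:periodic}
If the coefficients in Theorems~\ref{t:sound} and~\ref{t:light} are periodic, then $H$ has purely absolutely continuous spectrum, and so does the restriction of $\calM$ to $(\ker\calM)^\perp$.
\end{theorem}

Our last result concerns Schr\"odinger operators beyond three dimensions.

\begin{theorem}\label{t:five}
Let $d\in\{4,5\}$. Suppose that, for some $\kappa>d-4$,
\begin{equation}\label{eq:var}
\operatorname{Var}\bigg(\frac1{\vol B_R}\int_{B_R}V\bigg)\le CR^{-\kappa},\qquad R\ge1,
\end{equation}
where $B_R$ is a ball of radius $R$. Then the IDS of $-\Delta+V$ on $\R^d$ is log-H\"older continuous on $\R$.
\end{theorem}

\begin{remark}
A few comments on the scope of these results are in order.
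\begin{enumerate}
\item[(a)] Thomas's estimate gains one power of the complex quasimomentum, which corresponds to one derivative of $\gamma$. To our knowledge, no earlier result in three dimensions covers all isotropic media in a H\"older class with exponent below one, even in the periodic case. By \cite{Filonov}, isotropy cannot be dropped from Theorem~\ref{t:sound}.
\item[(b)] Condition \eqref{eq:var} involves only the two-point function of $V$. It holds if the covariance is $O(|x|^{-\kappa})$ with $\kappa<d$. It also holds, with $\kappa=2$, if $V-\Ex V$ is the divergence of a bounded field. No independence or mixing is required.
\item[(c)] We do not settle Simon's problem for arbitrary ergodic potentials in these dimensions, and we do not treat discontinuous media. We do not know whether the exponent $3/4$ is optimal.
\end{enumerate}
\end{remark}

All four theorems come from one count. As in \cite{DS,KLS,BK}, a positive density of modes allows one to impose a small density of linear conditions and still retain a mode. We multiply the modes by an exponential weight of slope $\zeta$, with $|\zeta|\approx\tau$ large, and spend conditions on the frequencies at which the weighted Laplacian is poorly invertible. There are too many such frequencies to remove them all. However, the medium matters only when it couples \emph{two} of them, and for most $\zeta$ such pairs are rare.

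Averaging over $\zeta$, in norms weighted by the square root of the symbol, is an idea of Haberman and Tataru \cite{HT} from the Calder\'on problem; see also \cite{Haberman}. The reduction to a Laplacian with lower order terms follows \cite{SU,CP}, except that we apply it to a smoothed coefficient. What we add is an averaged estimate in trace per unit volume. It needs no decay or periodicity of the coefficients, and it remains useful below one derivative.

\section{Preliminaries}

\subsection{Dimension per Unit Volume}

\begin{definition}
Let $(U_yu)(x)=u(x+y)$. A measurable, uniformly bounded family of operators $A_\omega$ between spaces $L^2(\R^d;\C^n)$ is \emph{covariant} if $A_{T_y\omega}=U_yA_\omega U_y^*$. For $A\ge0$ put $\tr A=\Ex\Tr(1_QA1_Q)$. A \emph{covariant subspace} $\calE$ is the range of a covariant orthogonal projection $P$, and $\dim\calE=\tr P$.
\end{definition}

We use the standard fact that the covariant operators form a von Neumann algebra on which $\tr$ is a faithful trace; see \cite{Lenz,LPV}. In particular, $\tr A^*A=\tr AA^*$. Note that $\nu_H(B)$ is the dimension of the range of $1_B(H)$.

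\begin{lemma}\label{l:dim}
\begin{enumerate}
\item[(i)] Let $A_1,\dots,A_N$ be covariant operators and $S_1,\dots,S_N$ covariant projections. If $v=0$ is the only $v\in\calE$ with $S_iA_iv=0$ for all $i$, then $\dim\calE\le\sum_i\tr S_i$.
\item[(ii)] For covariant $B$ and $\delta>0$, the projection $S(B,\delta)=1_{(\delta,\infty)}(|B|)$ has trace at most $\delta^{-2}\tr B^*B$, and $\|Bw\|\le\delta\|w\|$ on its kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
The partial isometry $W$ in the polar decomposition of the column $(S_iA_iP)_i$ satisfies $W^*W=P$ and $WW^*\le\bigoplus_iS_i$. This gives (i). Part (ii) follows from the spectral theorem.
\end{proof}

The \emph{spectral measure} of a bounded stationary matrix field $g$ is the finite positive measure $\sigma$ with
\[
\Ex\,\Tr\big(g(0)^*g(x)\big)=\int e^{i\xi\cdot x}\,d\sigma(\xi).
\]
Write $D=-i\nabla$. Let $\psi_1,\psi_2$ be bounded scalar functions of compact support, and let $B=\psi_1(D)\,g\,\psi_2(D)$. The expectation of the matrix trace of $g^*|\psi_1|^2(D)g$ is the Fourier multiplier $\int|\psi_1(k+\xi)|^2d\sigma(\xi)$. Therefore
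\begin{equation}\label{eq:HS}
\tr B^*B=(2\pi)^{-d}\iint|\psi_1(k+\xi)|^2\,|\psi_2(k)|^2\,dk\,d\sigma(\xi).
\end{equation}

\subsection{Resonant Pairs}
Let $d\ge3$, $\tau\ge2$, and $c\in[-\tau^2,\tau^2]$. Conjugating $-\Delta+c$ by $e^{\zeta\cdot x}$, where $\zeta\in\R^d$, gives the Fourier multiplier
\[
p(z)=z_1^2+\dots+z_d^2+c,\qquad z=k+i\zeta .
\]
We write $\Av$ for the average over the shell $\tau\le|\zeta|\le2\tau$, and we identify functions of $k$ with Fourier multipliers.

\begin{lemma}\label{l:vol}
For $\tau^{-1}\le a\le b$ and $\xi\in\R^d\setminus\{0\}$,
\begin{align*}
\Av\,\vol\{|k|\le4\tau:\ |p(z)|\le a\}&\le C\tau^{d-4}a^2\log\tau,\\
\Av\,\vol\{|k|\le4\tau:\ |p(z)|\le a,\ |p(z+\xi)|\le b\}&\le C\tau^{d-4}a^2\log\tau\cdot\frac{b^2}{\tau^2|\xi|^2}.
\end{align*}
\end{lemma}

\begin{proof}
Each average is at most $C\tau^{-d}$ times the Lebesgue measure of the corresponding subset of $\{z\in\C^d:|z|\le5\tau\}$. After a real rotation, $\xi$ points along the third axis.

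Put $z_\pm=z_1\pm iz_2$, so that $z_1^2+z_2^2=z_+z_-$. For fixed $z_+,z_3,\dots,z_d$, the condition $|p(z)|\le a$ confines $z_-$ to a disc of radius $a/|z_+|$. The admissible pairs $(z_1,z_2)$ thus have measure at most
\[
C\int_{|z_+|\le10\tau}\min\{\tau^2,\,a^2/|z_+|^2\}\,d^2z_+\le Ca^2\log\tau .
\]
The other coordinates contribute $C\tau^{2d-4}$, which proves the first bound. For the second, note that $p(z+\xi)-p(z)=2|\xi|z_3+|\xi|^2$. Hence $z_3$ lies in a fixed disc of radius $b/|\xi|$, in place of one of radius $5\tau$.
\end{proof}

Let $\Pi$ be the indicator of $\{|k|\le4\tau\}$. Given $\varepsilon\in[\tau^{-1},\tau^2]$, set $m=\max\{|p|,\varepsilon\}$.

\begin{lemma}\label{l:split}
Let $g$ be a stationary matrix field with $|g|\le M$ and spectral measure $\sigma$, and let $A>0$. The operator $K=\Pi m^{-1/2}g\,m^{-1/2}\Pi$ is a sum $K'+K''$ of covariant operators such that $\|K'\|\le CMA^{-1/2}$ for every $\zeta$ in the shell, and
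\[
\Av\,\tr (K'')^*K''\le C\tau^{d-4}(\log\tau)^3\int\min\Big\{1,\frac{A}{\tau^2|\xi|^2}\Big\}\,d\sigma(\xi).
\]
\end{lemma}

\begin{proof}
For $a\in2^{\Z}$ let $\Pi_a$ be the indicator of $\{|k|\le4\tau,\ a/2<m\le a\}$. It vanishes unless $\varepsilon\le a\le C\tau^2$, which leaves $O(\log\tau)$ values of $a$. Put
\[
K''=\sum_{ab\le A}\Pi_aK\Pi_b,\qquad K'=\sum_{ab>A}\Pi_aK\Pi_b .
\]
We have $\|\Pi_aK\Pi_b\|\le2M(ab)^{-1/2}$. The sum of these bounds along any row or column of $K'$ is at most $CMA^{-1/2}$, so Schur's test gives the estimate for $K'$.

The quantity $\tr(K'')^*K''$ is the sum of the same quantities for its blocks. By \eqref{eq:HS} and Lemma~\ref{l:vol}, a block with $a\le b$ contributes on average at most
\[
C\tau^{d-4}\log\tau\int\min\Big\{\frac ab,\ \frac{ab}{\tau^2|\xi|^2}\Big\}\,d\sigma(\xi).
\]
For $a>b$, exchange the roles of the two frequencies. There are $O((\log\tau)^2)$ blocks, and each has $ab\le A$.
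\end{proof}

\section{Counting Modes}

\subsection{Basics}
The following proposition contains the analysis common to all of our models. Norms without subscripts are $L^2$ norms or operator norms.

\begin{prop}\label{p:count}
Fix $d\ge3$, $n\ge1$, and $c_0>0$. There is a constant $C$ for which the following holds whenever $\tau\ge C$, $c\in[-c_0,c_0]$, and $J\ge1$.

For each multi-index $\alpha$ with $|\alpha|\le2$, let $G_\alpha=\sum_{j=0}^JG^j_\alpha$ be a sum of stationary $n\times n$ matrix fields with $|G_\alpha^j|\le M_j$. Let $\sigma_j$ be the sum over $\alpha$ of the spectral measures of $G^j_\alpha$. Put
\[
M=\sum_{j=0}^JM_j,\qquad \varepsilon_0=M_0+\frac{M^2}{\tau^2}+\frac1\tau,
\]
and assume $\varepsilon_0\le\tau$. Suppose that every element $v$ of a covariant subspace $\calE\subseteq L^2(\R^d;\C^n)$ satisfies, in the sense of distributions,
\begin{equation}\label{eq:main}
(-\Delta+c)v=\sum_{|\alpha|\le2}\tau^{-|\alpha|}\partial^\alpha(G_\alpha v)+\sum_{|\beta|\le1}\tau^{-|\beta|}\partial^\beta r_\beta
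\end{equation}
for some functions $r_\beta$ with $\|r_\beta\|\le\exp(-\tau^{4d+2})\|v\|$. Then
\begin{equation}\label{eq:count}
\dim\calE\le C\tau^{d-4}(\log\tau)^3\bigg(\varepsilon_0^2+J^4\sum_{j=1}^J\int\min\Big\{1,\frac{M_j^2}{\tau^2|\xi|^2}\Big\}\,d\sigma_j(\xi)\bigg).
\end{equation}
\end{prop}

\begin{notation}
We write $\calO(t)$ for any distribution $\sum_{|\beta|\le1}\tau^{-|\beta|}\partial^\beta r_\beta$ with $\|r_\beta\|\le Ct$.
\end{notation}

A linear weight is unbounded, so we use one that rises and falls on alternate slabs. Fix $\zeta$ with $\tau\le|\zeta|\le2\tau$, and put $R=\tau^{4d}$. Enlarge $\Omega$ by an independent uniform variable $\theta\in\R/2R\Z$, on which $T_x$ acts by adding $x\cdot\zeta/|\zeta|$. This does not change the traces of the operators already defined. It makes every $2R$-periodic function of $t=\theta+x\cdot\zeta/|\zeta|$ stationary.

Choose a smooth $2R$-periodic function $\varphi(t)$ with $|\varphi'|\le2\tau$, $|\varphi''|\le1$, $\varphi'(t+R)=-\varphi'(t)$, and
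\[
\varphi'=|\zeta|\quad\text{on }[\tfrac12\sqrt R,\,R-\tfrac12\sqrt R].
\]
Choose a $2R$-periodic cutoff $0\le\chi_+\le1$ that is supported in this interval modulo $2R$, equals $1$ on $[\sqrt R,R-\sqrt R]$, and has first and second derivatives $O(R^{-1/2})$. Put $\chi_-(t)=\chi_+(t-R)$. Then $\nabla\varphi=\pm\zeta$ on the support of $\chi_\pm$. Moreover $\chi_++\chi_-=1$ outside
\[
Z=\{x:\operatorname{dist}(t,R\Z)\le\sqrt R\},
\]
a set of density $2\tau^{-2d}$.

\subsection{The Conditions}

\begin{proof}[Proof of Proposition~\ref{p:count}]
For $v\in\calE$ set $y=e^\varphi v$ and $w_\pm=\chi_\pm y$. We impose covariant linear conditions that force $y=0$, and then add up their traces.

Note that $M\le\tau^{3/2}$. Also, $\varphi$ oscillates by at most $2\tau^{4d+1}$. Multiplication by $e^\varphi$ or by $\chi_\pm e^\varphi$ therefore turns the last sum in \eqref{eq:main} into $\calO(\tau^{-5}\|y\|)$.

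\smallskip
\emph{Step 1: the transition zones.} Multiply \eqref{eq:main} by $e^\varphi$ and move the weight inside the derivatives. This gives $-\Delta y=\sum_{|\beta|\le2}\partial^\beta q_\beta$, where
\[
\|q_\beta\|\le C\tau^{2-|\beta|}\|y\|\quad(|\beta|\le1),\qquad \|q_\beta\|\le CM\tau^{-2}\|y\|\quad(|\beta|=2).
\]
For a large constant $C_1$, it follows that $\|1_{|D|>C_1\tau}\,y\|\le\|y\|/4$. Put $B_0=1_Z\,1_{|D|\le C_1\tau}$, so that $\tr B_0^*B_0\le C\tau^{-d}$. Our first condition is
\begin{equation}\label{eq:c1}
S(B_0,1/4)\,y=0 .
\end{equation}
It implies $\|1_Zy\|\le\|y\|/2$, and hence
\begin{equation}\label{eq:lower}
\|y\|\le2\big(\|w_+\|+\|w_-\|\big).
\end{equation}

\smallskip
\emph{Step 2: high frequencies.} We treat $w=w_+$; for $w_-$, replace $\zeta$ by $-\zeta$ throughout. Multiply \eqref{eq:main} by $\chi_+e^\varphi$. The terms in which a derivative falls on $\chi_+$ are $\calO(\tau R^{-1/2}\|y\|)$, and $\tau R^{-1/2}\le\tau^{-5}$. Thus
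\begin{equation}\label{eq:conj}
p(z)\,w=\sum_{|\alpha|\le2}(iz/\tau)^\alpha(G_\alpha w)+\calO(\tau^{-5}\|y\|).
\end{equation}
For $|k|>4\tau$ we have $|p|\ge|k|^2/2$ and $|(z/\tau)^\alpha|\le C|k|^2/\tau^2$. Consequently,
\begin{equation}\label{eq:high}
\|(1-\Pi)w\|\le C\tau^{-2}\big(M\|w\|+\tau^{-5}\|y\|\big).
\end{equation}
Now apply $\Pi$ to \eqref{eq:conj}. Using \eqref{eq:high} and the bound $|z|\le5\tau$ on the support of $\Pi$, we obtain
\begin{equation}\label{eq:low}
p(z)\,\Pi w=\sum_{\alpha}\sum_{j=1}^J(iz/\tau)^\alpha\,\Pi G^j_\alpha\Pi w+r,
\end{equation}
where $\|r\|\le C\varepsilon_0\|w\|+C\tau^{-5}\|y\|$.

\smallskip
\emph{Step 3: low frequencies.} Take $\varepsilon=C_2\varepsilon_0$, with a large constant $C_2$ to be fixed below. Put
\[
h=m^{1/2}\Pi w,\qquad K^j_\alpha=\Pi m^{-1/2}G^j_\alpha m^{-1/2}\Pi .
\]
Our second condition is
\begin{equation}\label{eq:c2}
1_{|p|\le\varepsilon}\,\Pi w=0 .
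\end{equation}
It gives $\|m^{-1/2}p\,\Pi w\|=\|h\|$. Applying $m^{-1/2}$ to \eqref{eq:low} then yields
\begin{equation}\label{eq:h}
\|h\|\le25\sum_{\alpha}\sum_{j=1}^J\|K^j_\alpha h\|+\varepsilon^{-1/2}\|r\| .
\end{equation}
Let $N$ be the number of multi-indices $\alpha$, and set $\delta=(100NJ)^{-1}$. Discard any $j\ge1$ with $M_j=0$. Split each remaining $K^j_\alpha$ by Lemma~\ref{l:split} with $A=CM_j^2\delta^{-2}$, so that $\|(K^j_\alpha)'\|\le\delta$. Our remaining conditions are
\begin{equation}\label{eq:c3}
S\big((K^j_\alpha)'',\delta\big)\,h=0\qquad\text{for all }\alpha\text{ and all }j\ge1 .
\end{equation}
They give $\|K^j_\alpha h\|\le2\delta\|h\|$, so \eqref{eq:h} becomes $\|h\|\le2\varepsilon^{-1/2}\|r\|$. Therefore
\[
\|\Pi w\|\le\varepsilon^{-1/2}\|h\|\le\frac{C}{C_2}\|w\|+C\tau^{-4}\|y\|,
\]
with $C$ independent of $C_2$. Fix $C_2\ge4C$ and add \eqref{eq:high}. For large $\tau$ this gives $\|w_\pm\|\le C\tau^{-4}\|y\|$. By \eqref{eq:lower} we get $y=0$, and so $v=0$.

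\smallskip
\emph{Step 4: the count.} The maps from $v$ to $y$, $w_\pm$, and $h$ are bounded and covariant. By Lemma~\ref{l:dim}(i), $\dim\calE$ is at most the sum of the traces of the projections in \eqref{eq:c1}, \eqref{eq:c2}, and \eqref{eq:c3}, taken for both signs. This holds for every $\zeta$ in the shell, so we may average over $\zeta$.

Condition \eqref{eq:c1} contributes at most $C\tau^{-d}\le C\tau^{d-4}\varepsilon_0^2$. By Lemma~\ref{l:vol}, condition \eqref{eq:c2} contributes at most $C\tau^{d-4}\varepsilon_0^2\log\tau$. By Lemmas~\ref{l:dim}(ii) and~\ref{l:split}, the conditions \eqref{eq:c3} contribute at most
\[
CJ^2\tau^{d-4}(\log\tau)^3\sum_{j=1}^J\int\min\Big\{1,\frac{J^2M_j^2}{\tau^2|\xi|^2}\Big\}\,d\sigma_j(\xi).
\]
Adding these bounds proves \eqref{eq:count}.
\end{proof}

\section{Sound and Light}

\subsection{Basics}
In this section $d=3$ and $\tau$ is a large power of two. We may assume $3/4<s<1$.

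Fix a real even $\psi\in C_c^\infty(\R^3)$ that equals $1$ on the unit ball. For an $s$-medium $\gamma$ put
\[
f=\tfrac12\log\gamma,\qquad f_{\le\lambda}=\psi(D/\lambda)f,\qquad f^\flat=f_{\le\tau},\qquad f^\sharp=f-f^\flat .
\]
Also put $g=\nabla f^\flat$ and $\rho=e^{2f^\sharp}-1$. All these fields are stationary, and $f^\flat$ is bounded uniformly in $\tau$. The H\"older bound gives
\begin{equation}\label{eq:LP}
\begin{gathered}
|f^\sharp|+|\rho|\le C\tau^{-s},\qquad |\rho-2f^\sharp|\le C\tau^{-2s},\\
|g|\le C\tau^{1-s},\qquad |\nabla^2f^\flat|\le C\tau^{2-s}.
\end{gathered}
\end{equation}

\begin{definition}
Consider a term $\tau^{-|\alpha|}\partial^\alpha(Gv)$ with $|\alpha|\le2$ and $G$ stationary. It is \emph{small} if $|G|\le C\tau^{2-2s}$. It is \emph{principal} if the entries of $G$ are fixed linear combinations of fields $\partial_i\partial_jf^\flat$ and $\tau^2f^\sharp$, formed from finitely many $s$-media.
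\end{definition}

\begin{lemma}\label{l:media}
Suppose that, on a covariant subspace $\calE$, the distribution $-\Delta v$ is a fixed sum of boundedly many principal and small terms, plus $\calO(\exp(-2\tau^{14})\|v\|)$. Then
\[
\dim\calE\le C\tau^{3-4s}(\log\tau)^8 .
\]
\end{lemma}

\begin{proof}
Write
\[
\nabla^2f^\flat=\nabla^2f_{\le1}+\sum_{\lambda=1,2,4,\dots,\tau/2}\nabla^2(f_{\le2\lambda}-f_{\le\lambda}).
\]
The summand with index $\lambda$ is bounded by $C\lambda^{2-s}$, and its spectral measure is supported in $\{|\xi|\ge\lambda\}$. The field $\tau^2f^\sharp$ has the same two properties with $\lambda=\tau$.

Use these pieces as $G^1,\dots,G^J$ in Proposition~\ref{p:count}, so that $J=O(\log\tau)$. Put $\nabla^2f_{\le1}$ and the small terms into $G^0$. Then $M\le C\tau^{2-s}$ and $\varepsilon_0\le C\tau^{2-2s}\le\tau$. For the piece with index $\lambda$, the measure $\sigma_j$ has mass at most $C\lambda^{4-2s}$. Hence
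\[
\int\frac{M_j^2}{\tau^2|\xi|^2}\,d\sigma_j(\xi)\le C\tau^{-2}\lambda^{6-4s}\le C\tau^{4-4s}.
\]
The claim follows from \eqref{eq:count}.
\end{proof}

The next calculation serves for both models.

\begin{lemma}\label{l:divcurl}
Let $F,a,b\in L^2$ satisfy $\dv(\gamma F)=a$ and $\curl F=b$, and put $X=e^{f^\flat}F$. Then
\begin{equation}\label{eq:div}
\dv X=-g\cdot X-\dv(\rho X)-\rho\,g\cdot X+e^{-f^\flat}a .
\end{equation}
Moreover, up to principal and small terms in $X$, the distribution $-\Delta X$ equals
\begin{equation}\label{eq:source}
e^{-f^\flat}a\,g-\nabla(e^{-f^\flat}a)+e^{f^\flat}g\times b+\curl(e^{f^\flat}b).
\end{equation}
\end{lemma}

\begin{proof}
Since $\gamma F=e^{f^\flat}(1+\rho)X$ and $f^\flat$ is smooth, the product rule gives \eqref{eq:div}. It also gives $\curl X=g\times X+e^{f^\flat}b$. Because $g$ is a gradient,
\[
\nabla(g\cdot X)+\curl(g\times X)=2(\nabla^2f^\flat)X-(\Delta f^\flat)X+g\times\curl X+g\dv X ;
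\]
the two terms $\pm(g\cdot\nabla)X$ cancel. Inserting these identities into $-\Delta X=\curl\curl X-\nabla\dv X$, we find
\begin{align*}
-\Delta X={}&2(\nabla^2f^\flat)X-(\Delta f^\flat)X+2\nabla\dv(f^\sharp X)\\
&+\nabla\dv\big((\rho-2f^\sharp)X\big)+\nabla(\rho\,g\cdot X)+g\times(g\times X)\\
&-(1+\rho)(g\cdot X)g-g\dv(\rho X)+\eqref{eq:source}.
\end{align*}
The terms on the first line are principal. We also have
\[
g_i\dv(\rho X)=\dv(\rho g_iX)-\rho\,\nabla g_i\cdot X .
\]
By \eqref{eq:LP}, every remaining term other than \eqref{eq:source} is therefore a sum of small terms.
\end{proof}

\subsection{Acoustic Modes}

\begin{proof}[Proof of Theorem~\ref{t:sound}]
Let $u$ lie in the spectral subspace of $H$ for $[E-\eta,E+\eta]$, where $\eta\le\exp(-\tau^{15})$. Apply Lemma~\ref{l:divcurl} with
\[
F=\nabla u,\qquad b=0,\qquad a=(V-E)u-(H-E)u .
\]
Set $w=\tau e^{f^\flat}u$ and $v=(X,w)$. The map $u\mapsto v$ is covariant and bounded on the spectral subspace, and $\|u\|\le C\|v\|$. Its range $\calE$ is thus a covariant subspace. By Lemma~\ref{l:dim}(i), $\nu_H([E-\eta,E+\eta])\le\dim\calE$.

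The part $(V-E)u$ of $a$ is $\tau^{-1}w$ times a bounded stationary field, so it contributes small terms to \eqref{eq:source}. The part $(H-E)u$ contributes $\calO(\tau\eta\|v\|)$.

It remains to find the equation for $w$. From $\nabla w=gw+\tau X$ we get
\[
-\Delta w=-(\Delta f^\flat)w-|g|^2w-\tau g\cdot X-\tau\dv X .
\]
When we substitute \eqref{eq:div}, the terms $\tau g\cdot X$ cancel, leaving
\begin{align*}
-\Delta w={}&-(\Delta f^\flat)w+2\tau\dv(f^\sharp X)\\
&-|g|^2w+\tau\dv\big((\rho-2f^\sharp)X\big)+\tau\rho\,g\cdot X-\tau e^{-f^\flat}a .
\end{align*}
The first line consists of principal terms. The second consists of small terms, up to $\calO(\tau\eta\|v\|)$. Lemma~\ref{l:media} now gives
\begin{equation}\label{eq:final}
\nu_H\big([E-\eta,E+\eta]\big)\le C\tau^{3-4s}(\log\tau)^8,
\end{equation}
uniformly for $E$ in a compact set. Let $\tau$ be the largest power of two with $\tau^{15}\le\log(1/\eta)$. Since $s>3/4$, the theorem follows.
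\end{proof}

\subsection{Electromagnetic Modes}

\begin{proof}[Proof of Theorem~\ref{t:light}]
Suppose that $\eta\le\exp(-\tau^{15})$ and $\eta<|E|$. Let $(u_1,u_2)$ lie in the spectral subspace of $\calM$ for $[E-\eta,E+\eta]$, and put $F_j=\gamma_j^{-1/2}u_j$. This subspace lies in the range of $\calM$, so $\dv(\gamma_jF_j)=0$. Furthermore,
\[
\curl F_1=iE\gamma_2F_2+b_1',\qquad \curl F_2=-iE\gamma_1F_1+b_2',
\]
where $\|b_j'\|\le C\eta\|(u_1,u_2)\|$.

Define $f_j^\flat$ and $X_j=e^{f_j^\flat}F_j$ from the medium $\gamma_j$, and put $v=(X_1,X_2)$. The map $(u_1,u_2)\mapsto v$ is covariant, bounded, and boundedly invertible. Apply Lemma~\ref{l:divcurl} to each $F_j$, with $a=0$.

The errors $b_j'$ contribute $\calO(\tau\eta\|v\|)$ to \eqref{eq:source}. Apart from them, the third term of \eqref{eq:source} is small, because $\tau^{1-s}\le\tau^{2-2s}$. For $j=1$, what remains is $iE\curl(qF_2)$, with $q=e^{f_1^\flat}\gamma_2$. The smooth field $\tilde q=e^{f_1^\flat+2f_2^\flat}$ satisfies $|q-\tilde q|\le C\tau^{-s}$ and $|\nabla\tilde q|\le C\tau^{1-s}$. Hence
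\[
\curl(qF_2)=\curl\big((q-\tilde q)F_2\big)+\nabla\tilde q\times F_2-iE\tilde q\gamma_1F_1+\tilde q\,b_2'
\]
is a sum of small terms, up to $\calO(\eta\|v\|)$. The case $j=2$ is symmetric.

Lemma~\ref{l:media} therefore gives \eqref{eq:final} for $\nu_{\calM}$, and we choose $\tau$ as before.
\end{proof}

\subsection{Crystals}

\begin{proof}[Proof of Theorem~\ref{t:periodic}]
Take $\Omega$ to be the period torus. The trace is faithful, and all the shifted operators are unitarily equivalent. By Theorems~\ref{t:sound} and~\ref{t:light}, $H$ thus has no eigenvalues and $\calM$ has no nonzero eigenvalues.

A direct integral of a real-analytic family of self-adjoint operators with compact resolvent has no singular continuous spectrum \cite{FS}. This applies to the Floquet decomposition of $H$.

For $\calM$, consider the operator in $L^2(\gamma_1\,dx)$ defined by the form
\[
\|\gamma_2^{-1/2}\curl F\|^2+\|\dv(\gamma_1F)\|^2 .
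\]
Its fiber forms are quadratic polynomials in the quasimomentum. Their common domain embeds compactly in $L^2$ of the torus, by the Helmholtz decomposition. So this operator has no singular continuous spectrum either. Its part in the reducing subspace $\{\dv(\gamma_1F)=0\}$ is unitarily equivalent to the first diagonal block of $\calM^2$ on $(\ker\calM)^\perp$. The second block is treated in the same way.
\end{proof}

\section{Potentials}

\begin{proof}[Proof of Theorem~\ref{t:five}]
We may decrease $\kappa$ so that $d-4<\kappa<2$. Let $\sigma$ be the spectral measure of $V-\Ex V$. For $|\xi|\le1/R$, the mean of $e^{i\xi\cdot x}$ over the ball of radius $R$ about the origin has real part at least $\cos1$. Hence \eqref{eq:var} implies $\sigma(\{|\xi|\le\lambda\})\le C\lambda^\kappa$ for $\lambda\le1$. Since $\sigma$ is finite, this bound holds for all $\lambda>0$. It follows that
\[
\int\min\Big\{1,\frac1{\tau^2|\xi|^2}\Big\}\,d\sigma(\xi)\le C\sum_{l\ge0}4^{-l}\,\sigma\big(\{|\xi|\le2^l/\tau\}\big)\le C\tau^{-\kappa}.
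\]

Let $H=-\Delta+V$, and let $\calE$ be its spectral subspace for $[E-\eta,E+\eta]$, where $\eta=\exp(-\tau^{4d+2})$. With $c=\Ex V-E$, every $v\in\calE$ satisfies
\[
(-\Delta+c)v=(\Ex V-V)v+(H-E)v .
\]
This is \eqref{eq:main} with $J=1$ and $G^1_0=\Ex V-V$, all other coefficients being zero. Here $M\le C$ and $\varepsilon_0\le C/\tau$. Proposition~\ref{p:count} gives
\[
\nu_H\big([E-\eta,E+\eta]\big)\le C\tau^{d-4-\kappa}(\log\tau)^3,
\]
uniformly for $E$ in a compact set. The exponent of $\tau$ is negative, and $\tau=(\log(1/\eta))^{1/(4d+2)}$.
\end{proof}

\section{Questions and Open Problems}

The exponent $3/4$ arises twice in Lemma~\ref{l:media}: once from the terms that are quadratic in $\log\gamma$, and once from the resonant pairs. Lowering it by this method would require a finer treatment of both.

\begin{question}
What is the infimum of the exponents $s$ for which periodic $s$-media on $\R^3$ have no flat bands? Is the answer the same for jumps of the IDS of stationary $s$-media?
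\end{question}

The media used in practice are usually discontinuous, and \eqref{eq:LP} fails for them.

\begin{question}
Does Theorem~\ref{t:light} hold for piecewise constant isotropic media with smooth interfaces?
\end{question}

In Theorem~\ref{t:five}, the hypothesis \eqref{eq:var} controls the long waves in $V$. A wave of frequency below $1/\tau$ couples resonant frequencies for every $\zeta$, so averaging gains nothing for it.

\begin{question}
Can \eqref{eq:var} be omitted when $d=5$, or can slowly decaying long-wave fluctuations produce a jump?
\end{question}

For a bounded potential, frequencies of size $\lambda\ge1$ contribute about $\tau^{d-6}\lambda^{-2}$ to \eqref{eq:count}. Those of size $\tau$ are thus harmless up to dimension seven.

\begin{question}
Which conditions on the low frequencies of a bounded stationary potential ensure continuity of the IDS for $d=6$ and $d=7$?
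\end{question}

\end{document}
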